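\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bF}{\mathbf F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fe}{\mathfrak e}
\newcommand{\vol}{\operatorname{vol}}

\title[Yang--Mills energy identity]{Yang--Mills energy identity over degenerating Einstein manifolds in all dimensions and the failure of quantization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
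We prove an energy identity for Yang--Mills connections of bounded energy over non-collapsed degenerating Einstein manifolds of any dimension $n\ge4$, without $L^{n/2}$ or Morrey bounds on the curvatures. In dimension four we also allow collapse, provided the Euler numbers are bounded. The bubbles are counted by a measure, and we show that it cannot be replaced by a finite sum of four-dimensional bubbles. For every $n\ge5$ there are examples over closed Ricci-flat manifolds which lose energy but have no four-dimensional bubble. For $n=6$ the lost energy can contain an arbitrary finite measure on a singular torus, even for Hermitian--Yang--Mills connections.
\end{abstract}
\maketitle

\section{Introduction}

A sequence of Yang--Mills connections can lose energy in the limit, and over a fixed manifold it is known where this energy goes. In dimension four, Uhlenbeck's theorems \cite{Uh} lead to a finite bubble tree which accounts for all of it \cite{DK,Ri}. In dimension $n>4$, Tian \cite{Ti} showed that the lost energy is an $(n-4)$-rectifiable measure. After a conditional result of Rivi\`ere \cite{Ri}, Naber and Valtorta \cite{NV} proved that its density is almost everywhere a finite sum of energies of Yang--Mills connections on $\R^4$.

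Chen and Zhu \cite{CZ} let the base degenerate. Over non-collapsed Einstein $4$-manifolds they proved that the lost energy is the sum of the energies of finitely many bubbles, which live over $\R^4$, Ricci-flat ALE spaces, or quotients $\R^4/\Gamma$. Their extension to $n>4$ assumes $L^{n/2}$ bounds on both curvatures, and under these bounds no $L^2$ energy is lost. The related work \cite{CCZ} on Dirac systems also assumes an $L^{n/2}$ bound on the Riemannian curvature. Chen and Zhu asked what happens for $n>4$ when only the Yang--Mills energy is bounded. In this paper we show that an energy identity still holds, and that quantization does not.

Fix a compact Lie group $G$ with an invariant inner product on its Lie algebra. Let $(M_j,g_j)$ be closed connected Einstein $n$-manifolds, $n\ge4$, and let $A_j$ be Yang--Mills connections on $G$-bundles over them, with
\begin{equation}\label{hyp}
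|Ric(g_j)|\le n-1,\qquad \operatorname{diam}M_j\le D,\qquad \int_{M_j}|F_{A_j}|^2dV\le E_0 .
\end{equation}
We assume one of the following.
\begin{itemize}
\item[(H1)] The volumes of the $M_j$ are bounded away from zero.
\item[(H2)] $n=4$ and the Euler numbers $\chi(M_j)$ are bounded.
\end{itemize}

In this generality the number of bubbles is unbounded, so we first explain how to count them. As in \cite{CN,NV}, the \emph{regularity scale} of $(g,A)$ is the $1$-Lipschitz function
\[
r(x)=\sup\{s\le1:\ |F_A|^2+|Rm|^2\le s^{-4}\text{ on }B(x,s)\}.
\]
Let $\cK$ be the space of pairs $(h,B)$ on the open unit ball of $\R^n$, modulo $O(n)\times G$, where $h$ is an Einstein metric in normal coordinates, $B$ is a Yang--Mills connection in radial gauge, and $|F_B|^2+|Rm(h)|^2\le1$. It is compact and metrizable in the $C^\infty_{loc}$ topology. Pulling $(r(x)^{-2}g,A)$ back by $\exp_x$ gives a germ $b(x)\in\cK$. Put
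\[
\fB=\{(h,B)\in\cK:\ F_B(0)\ne0\}.
\]
Pass to a subsequence so that the $M_j$ converge to a space $X$ in the Hausdorff sense inside a compact metric space $W$. Push $r_j^{-4}dV$ forward by $x\mapsto(x,b_j(x))$, and let $\fm_j$ be the restriction of the result to $W\times\fB$. Under (H1), a ball $B(x,r(x)/2)$ has $r^{-4}dV$-measure comparable to $r(x)^{n-4}$. Thus $\fm_j$ counts non-flat pieces, each with its $(n-4)$-dimensional size.

\begin{thm}\label{main}
Assume \eqref{hyp} and either {\rm(H1)} or {\rm(H2)}. Along a subsequence, $r_j$ converges uniformly to a function $r_\infty$ on $X$, and $\fm_j$ converges vaguely on $W\times\fB$. Let $\Sigma=\{r_\infty=0\}$, and let the \emph{bubble measure} $\fm$ be the restriction of the limit to $\Sigma\times\fB$.
\begin{itemize}
\item[(1)] Under {\rm(H1)}, $\cH^{n-4}(\Sigma)<\infty$, and on $X\setminus\Sigma$ the pairs $(g_j,A_j)$ converge smoothly, up to diffeomorphism and gauge, to a pair $(g_\infty,A_\infty)$.
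\item[(2)] For every continuous function $f$ on $W$,
\begin{equation}\label{identity}
\lim_{j\to\infty}\int_{M_j}f|F_{A_j}|^2dV=\int_{X\setminus\Sigma}f|F_{A_\infty}|^2dV+\int_{\Sigma\times\fB}f(x)\,|F_B|^2(0)\,d\fm .
\end{equation}
If $\vol M_j\to0$, the first term on the right is omitted.
\item[(3)] Under {\rm(H1)}, $\fm$-almost every $(x,b)$ comes from an entire bubble. That is, along a subsequence there are $x_j\to x$ such that $(M_j,r_j(x_j)^{-2}g_j,A_j,x_j)$ converges to a complete Ricci-flat limit space with a Yang--Mills connection. The convergence is smooth outside a closed set of Hausdorff dimension at most $n-4$, and the germ at the base point is $b$.
\end{itemize}
\end{thm}

\begin{rem}
The inequality $\ge$ in \eqref{identity} is lower semicontinuity. Equality says that necks carry no energy. For $n=4$ under (H1), $r^2|F|$ tends to zero on the necks of the bubble tree of \cite{CZ}. Hence $\fm$ is the sum of the images of $r^{-4}dV$ over the finitely many bubbles, and the last term of \eqref{identity} with $f=1$ is the sum of their energies. This is \cite[Theorem 1.1]{CZ}.

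Under collapse a diffuse measure is needed even for $n=4$. For example, take the product of flat square tori of areas $1$ and $j^{-2}$, and the $U(1)$-connection with constant curvature and degree $j$ on the first factor. Its energy is independent of $j$ and spreads evenly over the limit torus.
\end{rem}

Theorem \ref{main} rests on an estimate which is linear in the energy.

\begin{thm}\label{estimate}
Let $A$ be a Yang--Mills connection over a closed Einstein $n$-manifold with $n\ge4$ and $|Ric|\le n-1$. If $n>4$, assume that all unit balls have volume at least $v_0>0$. Then
\[
\int_M\Big(\frac{|F_A|+|Rm|}{r^2}+|\nabla^2F_A|+|\nabla^2Rm|\Big)dV\le C\int_M\big(1+|F_A|^2+|Rm|^2\big)dV .
\]
Here $C=C(n,v_0,G)$, and for $n=4$ the constant depends only on $G$.
\end{thm}

Over a base of bounded sectional curvature, an $L^1$ bound for $\nabla^2F_A$ in terms of the energy is due to Naber and Valtorta \cite{NV}.

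The theorems of \cite{CZ} and \cite{NV} together suggest the following stronger statement under (H1).
\begin{itemize}
\item[(Q)] The lost energy is an $(n-4)$-rectifiable measure. Its density is almost everywhere a finite sum of energies of Yang--Mills connections over four-dimensional spaces, whose products with $\R^{n-4}$ are blow-up limits of the sequence.
\end{itemize}
This is false in every dimension $n\ge5$. Let $N$ be the Kummer surface of the square torus $T$, and let $T^k=\R^k/\Z^k$. On $\mathfrak{so}(3)\cong\mathfrak{su}(2)$ we use the norm $|\xi|^2=-\operatorname{tr}\xi^2$ of $\mathfrak{su}(2)$.

\begin{thm}\label{failure}
There are Ricci-flat product metrics on $M_j=N\times T^{n-4}$ converging to $(T/\pm1)\times T^{n-4}$, and Yang--Mills connections $A_j$, with the following properties. Here $S$ is the singular set of the limit, a union of sixteen tori.
\begin{itemize}
\item[I.] Let $n\ge5$ and let $\theta>4\pi^2$ be any number close enough to $4\pi^2$. With $G=SO(3)$, the measures $|F_{A_j}|^2dV$ can be made to converge to $\theta\cH^{n-4}$ on two components of $S$, while no non-flat blow-up limit of $A_j$ is pulled back from a four-dimensional factor. Moreover $s^{4-n}\int_{B(x,s)}|F_{A_j}|^2$ is bounded uniformly in $j,x,s$.
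\item[II.] Let $n=6$ and let $\nu$ be any finite Borel measure on one component of $S$. With $G=SU(2)$, the $A_j$ can be chosen Hermitian--Yang--Mills, with
\[
|F_{A_j}|^2dV\rightharpoonup4\pi^2\,\cH^2|_S+\nu .
\]
\end{itemize}
\end{thm}

Taking $\nu$ to be a point mass and multiplying by tori, we see that rectifiability itself fails for all $n\ge6$. We do not decide whether it can fail for $n=5$, and we do not treat collapse for $n>4$.

We now describe the proof of Theorem \ref{estimate}. The refined Kato inequality, which is also the key to \cite{CZ}, bounds the square root of the curvature in $W^{1,2}$. It remains to prove a Hardy inequality with weight $r^{-2}$. Such inequalities hold when the set where the weight blows up is thin at all scales \cite{KZ}. A Morrey bound on the energy would give this thinness, but by Theorem \ref{failure}.II there is none. We show instead that the sublevel sets of $r$ are thin apart from exceptional sets, whose sizes are summable over all scales (Proposition \ref{decomp}).

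\textbf{Notation.} We write $V(x,s)=\vol B(x,s)$. The positive constants $c$ and $C$ may change from one occurrence to the next. A dyadic number is an integer power of $2$.

Section \ref{sec:ex} contains the proof of Theorem \ref{failure} and does not use Theorems \ref{main} and \ref{estimate}. Section \ref{sec:pre} collects the analytic tools. Theorems \ref{estimate} and \ref{main} are proved in Section \ref{sec:main}.

\section{Failure of quantization over Kummer degenerations}\label{sec:ex}

Let $T=\C^2/(\Z+i\Z)^2$ and let $P$ be its group of $2$-torsion points. Let $N\to T/\pm1$ be the minimal resolution, with exceptional curves $C_p$, $p\in P$. Let $g_\varepsilon$ be the Ricci-flat K\"ahler metric whose class is the flat class minus $\frac\pi2\varepsilon^2\sum[C_p]$. By uniqueness, a holomorphic or antiholomorphic isometry of $T$ which preserves $P$ induces an isometry of $g_\varepsilon$.

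We use the gluing description of these metrics \cite{Do,Ji}. As $\varepsilon\to0$, $g_\varepsilon$ converges to the flat orbifold, smoothly away from the $C_p$. The metrics $\varepsilon^{-2}g_\varepsilon$ have uniformly bounded geometry. Under dilation about $p$ they converge smoothly on compact sets to the Eguchi--Hanson space $Y\to\C^2/\pm1$, whose metric is
\[
f^{-1}d\varrho^2+\tfrac14\varrho^2(\sigma_1^2+\sigma_2^2+f\sigma^2),\qquad f=1-\varrho^{-4},\quad \varrho\ge1 .
\]
Here $\sigma_1,\sigma_2,\sigma$ is the standard invariant coframe of $\R P^3$, and the exceptional curve is $C_Y=\{\varrho=1\}$. We write $\iota(z)=iz$ and $\kappa(z)=\bar z$, on both $N$ and $Y$. Let $\dot W^{1,2}\subset L^4$ be the completion of the compactly supported sections over $Y$ in the norm $\|\nabla\cdot\|_{L^2}$.

\subsection{A five-dimensional bubble}
The line bundle $\Lambda=\mathcal O(C_Y)$ has an anti-self-dual connection $B_0$. Regard $\mathfrak g=\Lambda\oplus\R e_3$ as an $\mathfrak{so}(3)$-bundle. Off $C_Y$ it has a frame $e_1,e_2=ie_1,e_3$, with $[e_1,e_2]=e_3$ and $|e_a|^2=\frac12$. In this frame, for the appropriate sign of $\sigma$, the connection and the canonical holomorphic section of $\Lambda$ are
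\[
B_0=\varrho^{-2}\sigma\,e_3,\qquad \phi_0=\Big(\frac{\varrho^2-1}{\varrho^2+1}\Big)^{1/2}e_1 .
\]
One computes $\int_Y|F_{B_0}|^2=4\pi^2$. The section $\phi_0$ is harmonic, and $\eta_0=d_{B_0}\phi_0$ is a $(1,0)$-form in $L^2$. Let $P_a$ be the rotation by $\pi$ about $e_a$. The group $U(2)$ lifts to $\mathfrak g$ fixing the frame, and $\kappa$ lifts by $P_1$. These lifts preserve $B_0$ and $\phi_0$.

We now turn on a $dt$-component, much as a Higgs field is turned on for the dyonic instantons of \cite{LT}.

\begin{lem}\label{model}
For each $v>0$ there is a smooth Yang--Mills connection on $Y\times\R$ of the form
\[
\cA=B+v\phi\,dt,\qquad B=k(\varrho)\sigma e_3,\quad \phi=h(\varrho)e_1,\quad 0\le h\le1,
\]
with the following properties.
\begin{itemize}
\item[(a)] $k$ decays exponentially and $1-h=O(\varrho^{-2})$, with the corresponding bounds on derivatives.
\item[(b)] As $v\to0$, $B-B_0\to0$ in $\dot W^{1,2}$ and $\eta:=d_B\phi\to\eta_0$ in $L^2$.
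\item[(c)] $\theta(v)=\int_Y|F_\cA|^2$ is continuous, exceeds $4\pi^2$, and tends to $4\pi^2$ as $v\to0$.
\end{itemize}
\end{lem}

\begin{proof}
Consider pairs $B=B_0+ae_3$ and $\phi\in W^{1,2}_{loc}(\Lambda)$ which are invariant under $U(2)$ and $\kappa$, with $a\in\dot W^{1,2}$ and $\phi-\phi_0\in L^4$. They have the stated form with real $k$ and $h$. In particular $d^*a=0$, so
\[
\int_Y|F_\cA|^2=4\pi^2+\tfrac12\|\nabla a\|^2+v^2\|d_B\phi\|^2 .
\]
Replacing $h$ by $\min(|h|,1)$ does not increase this quantity, and the Sobolev inequality bounds $\|1-h\|_{L^4}$ by $C\|d_B\phi\|$. Hence a minimizer with $0\le h\le1$ exists. By symmetric criticality it solves the Yang--Mills equation, which here reads $d_B^*d_B\phi=0$ and $d^*da=v^2\phi*d_B\phi$. Since $\phi$ is bounded, $a\in W^{2,2}_{loc}$, and smoothness follows by bootstrapping. In terms of $k$ and $h$ the equations are
\[
(\varrho k')'=\Big(\frac4\varrho+\frac{v^2\varrho h^2}f\Big)k,\qquad(\varrho^3fh')'=\frac{4\varrho k^2h}f .
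\]
Since $k\to0$ and $h\to1$ at infinity, they give (a).

Comparison with $(B_0,\phi_0)$ gives $\|\nabla a\|=O(v)$ and $\|\eta\|\le\|\eta_0\|$. A weak limit of $\phi-\phi_0$ as $v\to0$ is $B_0$-harmonic and in $L^4$, so it vanishes. Thus $\eta\rightharpoonup\eta_0$, and the bound on the norms makes the convergence strong. This proves (b).

Finally, $\theta$ is an infimum of affine functions of $v^2$, so it is concave in $v^2$ and continuous. We have $\eta\ne0$, because $\phi$ vanishes on $C_Y$ but not identically. This gives (c).
\end{proof}

Over a Ricci-flat base, the gauge-fixed linearization of the Yang--Mills equation is $L=\nabla^*\nabla+\mathcal F$, where $\mathcal F$ is an algebraic term linear in the curvature of the connection \cite{BL}. Write $Q(\alpha)=\int\langle L\alpha,\alpha\rangle$. At $\cA$,
\[
Q(\alpha)=\|\nabla_t\alpha\|^2+\int q_v(\alpha(t))\,dt,\qquad q_v(\beta)=\int_Y|\nabla_B\beta|^2+\langle\mathcal F\beta,\beta\rangle .
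\]
Here $\nabla_t=\partial_t+v[\phi,\cdot]$, and $\beta$ is a section of $(T^*Y\oplus\R dt)\otimes\mathfrak g$. Let $q_0$ be the corresponding form for $B_0$.

\begin{lem}\label{kernel}
The form $q_0$ is non-negative on $\dot W^{1,2}$. The elements of its kernel which are invariant under $\iota$ and $\kappa$ are the real multiples of $\eta_0$.
\end{lem}

\begin{proof}
On the $dt$-component and on the $e_3$-component, $q_0$ is the Dirichlet integral. On $\Lambda$-valued $1$-forms on $Y$ we have $q_0(b)=2\|d_{B_0}^+b\|^2+\|d_{B_0}^*b\|^2$. This form is preserved by multiplication by $i$ and by the parallel complex structures $I,J$ of $Y$. Its kernel is therefore $\mathcal V\oplus J\mathcal V$, where $\mathcal V\ni\eta_0$ is the part of type $(1,0)$.

We claim that $\dim_\C\mathcal V=1$. The conjugate of an element of $\mathcal V$ is a form $\gamma\in\Omega^{0,1}(\Lambda^{-1})$ in $L^4$ with $\bar\partial\gamma=0$ and $\bar\partial^*\gamma=0$. The scalar form $\phi_0\gamma$ is $\bar\partial$-closed, and $|\bar\partial^*(\phi_0\gamma)|\le C|\eta_0||\gamma|\in L^{4/3}$. Let $w\in\dot W^{1,2}$ solve $\bar\partial^*\bar\partial w=\bar\partial^*(\phi_0\gamma)$. The harmonic $1$-form $\phi_0\gamma-\bar\partial w$ has subharmonic norm and lies in $L^2+L^4$, so it vanishes. Hence $w$ is holomorphic along $C_Y$, and so constant there.

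Suppose this constant is zero. Locally $\gamma=\bar\partial\gamma_0$, and $w-\phi_0\gamma_0$ is holomorphic and vanishes on $C_Y$. So $w/\phi_0$ is a smooth section with $\bar\partial(w/\phi_0)=\gamma$. It is harmonic and in $L^4$, so it vanishes, and $\gamma=0$. Thus $\gamma\mapsto w|_{C_Y}\in\C$ is injective, which proves the claim.

Since $\iota$ fixes $\eta_0$ and sends $J$ to $-J$, it acts by $-1$ on $J\mathcal V$. The map $\kappa$ fixes $\eta_0$ and negates $i\eta_0$.
\end{proof}

Put $\ell=\pi/v$. The connection $\cA$ is also invariant under $t\mapsto t+\ell$, and under $t\mapsto-t$ lifted by $P_3$. Call a form on $Y\times\R$ \emph{invariant} if it is fixed by these two maps and by $\iota$ and $\kappa$.

\begin{lem}\label{coercive}
For small $v$ there is $c_v>0$ such that $Q(\alpha)\ge c_v\|\nabla\alpha\|^2$ for all compactly supported invariant $1$-forms $\alpha$ on $Y\times\R/\ell\Z$.
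\end{lem}

\begin{proof}
Fix a compactly supported radial cut-off $\zeta$ such that $\|(1-\zeta)\eta\|\le\frac14\|\eta\|$ for all small $v$. The form $q_0$ is a compact perturbation of the Dirichlet integral, and $q_v\to q_0$ in norm by Lemma \ref{model}(b). By Lemma \ref{kernel} there is $c_0>0$, independent of small $v$, such that $q_v(\beta)\ge c_0\|\nabla_B\beta\|^2$ whenever $\beta$ is fixed by $\iota,\kappa$ and $\langle\beta,\zeta\eta\rangle=0$. Here $\langle\cdot,\cdot\rangle$ is the $L^2$ product on $Y$.

Write $\alpha=p(t)\eta+\beta(t)$ with $\langle\beta(t),\zeta\eta\rangle=0$. The function $p$ is odd, because $P_3\eta=-\eta$. We have $\eta=d_\cA\phi$ and $d_\cA^*d_\cA\phi=0$, so $L\eta=0$ by gauge invariance. Therefore
\[
L(p\eta)=-p''\eta-2vp'[\phi,\eta].
\]
It follows that $Q(p\eta)=\|p'\|^2\|\eta\|^2$ and
\begin{align*}
Q(p\eta,\beta)&=\int p'\,\langle\eta,\partial_t\beta+2v[\phi,\beta]\rangle\,dt\\
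&=\int p'\Big(\langle(1-\zeta)\eta,\nabla_t\beta+v[\phi,\beta]\rangle+2v\langle\zeta\eta,[\phi,\beta]\rangle\Big)dt .
\end{align*}
The eigenvalues of $\partial_t$ lie in $2iv\Z$, and those of $v[\phi,\cdot]$ are $0$ and $\pm ivh$. Hence $\|v[\phi,\beta]\|\le\|\nabla_t\beta\|$. With the Sobolev inequality this gives
\[
2|Q(p\eta,\beta)|\le\|p'\|\,\|\eta\|\,\|\nabla_t\beta\|+Cv\|p'\|\,\|\nabla_B\beta\| .
\]
Since $Q(\beta)\ge\|\nabla_t\beta\|^2+c_0\|\nabla_B\beta\|^2$, we obtain $Q(\alpha)\ge c(\|p'\|^2+\|\nabla\beta\|^2)$ for small $v$. Finally $2v\|p\|\le\|p'\|$, as $p$ has mean zero.
\end{proof}

\subsection{Proof of Theorem \ref{failure}.I}
By Lemma \ref{model}(c) we can fix a small $v$ with $\theta(v)=\theta$. We glue two copies of $\cA$ by the method of Taubes \cite{Ta}, working on $(N,\varepsilon^{-2}g_\varepsilon)\times\R/2\ell\Z$.

\emph{Step 1: the approximate solution.} The points $p_+=0$ and $p_-=(\frac{1+i}2,0)$ are fixed by $\iota$ and $\kappa$. They are exchanged by the translation $\tau$ by $p_-$. Let $R$ be large, and let $\varepsilon$ be small depending on $R$. Let $\chi_R$ be a standard cut-off, equal to $1$ for $\varrho\le R$ and to $0$ for $\varrho\ge2R$. Near $C_{p_\pm}$ use the bundle $\mathfrak g$ with the connection
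\[
\chi_Rk\sigma e_3\pm v\big(1-\chi_R(1-h)\big)e_1\,dt .
\]
For $\varrho\ge2R$ the change of frame $\exp(\mp vte_1)$, which has period $2\ell$, turns this into the product connection. Extend by the product connection over the rest of $N$, and call the result $A_0$.

Five symmetries of $A_0$ act on the frames as follows. They generate a finite group, and we work with forms invariant under it.
\[
\begin{array}{l|ccccc}
&\iota&\kappa&\tau&t\mapsto-t&t\mapsto t+\ell\\\hline
\text{frames near }C_{p_\pm}&1&P_1&P_3&P_3&1\\
\text{product frame}&1&P_1&P_3&P_3&P_1
\end{array}
\]
Use the norms
\[
\|\alpha\|_{\mathcal X}=\|\nabla\alpha\|_{L^2}+\|\alpha\|_{C^{2,1/2}},\qquad\|\xi\|_{\mathcal Y}=\|\xi\|_{L^2_tL^{4/3}_N}+\|\xi\|_{C^{0,1/2}} .
\]
For the Eguchi--Hanson metric, $d_{A_0}^*F_{A_0}$ is supported in $R\le\varrho\le2R$, and by Lemma \ref{model}(a) it is $O(R^{-4})$ together with its derivatives. For fixed $R$, the error caused by the metric tends to zero with $\varepsilon$. So we may assume $\|d_{A_0}^*F_{A_0}\|_{\mathcal Y}\le C/R$.

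\emph{Step 2: the linear estimate.} On each slice $N\times\{t\}$, invariant forms satisfy
\begin{equation}\label{sob}
\|\alpha(t)\|_{L^4}\le C\|\nabla^N\alpha(t)\|_{L^2}
\end{equation}
with a uniform constant. This inequality is scale invariant, so it suffices to check it for $g_\varepsilon$. These metrics have uniform Sobolev and Poincar\'e constants. By Kato's inequality it is therefore enough to bound $\|\alpha(t)\|_{L^2(\Omega)}$, where $\Omega$ is the complement in $T/\pm1$ of fixed small balls around $P$. This bound holds because there is no non-zero invariant parallel form on $\Omega$. Indeed, a parallel form equals $\xi\,dt$ with $\xi\in\mathfrak{so}(3)$ constant, and invariance under $\kappa$ and $\tau$ gives $P_1\xi=P_3\xi=\xi$, so $\xi=0$.

Choose logarithmic radial cut-offs with $\beta_+^2+\beta_-^2+\beta_0^2=1$, where $\beta_\pm$ is supported in $\{\varrho\le R\}$ near $C_{p_\pm}$ and equals $1$ on $\{\varrho\le\sqrt R\}$. Then $\|d\beta_i\|_{L^4(N)}\to0$ as $R\to\infty$. At $A_0$ we have
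\[
Q(\alpha)=\sum_iQ(\beta_i\alpha)-\sum_i\int|d\beta_i|^2|\alpha|^2,
\]
and the same identity holds with $\|\nabla\cdot\|^2$ in place of $Q$. By \eqref{sob}, the last sum is $o(1)\|\nabla\alpha\|^2$. For small $\varepsilon$, Lemma \ref{coercive} gives $Q(\beta_\pm\alpha)\ge\frac12c_v\|\nabla(\beta_\pm\alpha)\|^2$. On each slice, the $L^2$ norm of $F_{A_0}$ over the support of $\beta_0$ is $o(1)$. Hence $Q(\beta_0\alpha)\ge\|\nabla(\beta_0\alpha)\|^2-o(1)\|\nabla\alpha\|^2$.

Altogether $Q(\alpha)\ge c\|\nabla\alpha\|^2$, uniformly for large $R$. By \eqref{sob} and the local Schauder estimates, $L:\mathcal X\to\mathcal Y$ has a uniformly bounded inverse on invariant forms.

\emph{Step 3: the solution.} For $A=A_0+\alpha$ consider the equation
\[
0=d_A^*F_A+d_Ad_{A_0}^*\alpha=d_{A_0}^*F_{A_0}+L\alpha+\alpha*\nabla\alpha+\alpha*\alpha*\alpha .
\]
We have
\[
\sup_t\|\alpha(t)\|_{L^4}\le C\big(\|\alpha\|_{L^2_tL^4_N}+\|\nabla\alpha\|_{L^4}\big)\le C\|\alpha\|_{\mathcal X}.
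\]
By H\"older's inequality the quadratic and cubic terms are uniformly bounded multilinear maps from $\mathcal X$ to $\mathcal Y$. The contraction principle gives a solution with $\|\alpha\|_{\mathcal X}\le C/R$, and it is smooth. Applying $d_A^*$ to the equation gives $d_A^*d_A(d_{A_0}^*\alpha)=0$. Thus $d_Ad_{A_0}^*\alpha=0$, and $A$ is Yang--Mills. Also $F_A-F_{A_0}\to0$ in $L^2$ and uniformly as $R\to\infty$.

\emph{Step 4: the limit.} Take $R_j\to\infty$ and $\varepsilon_j=1/(2\ell m_j)$, with sufficiently large integers $m_j$. Pull $A$ back to the $m_j$-fold cover of the circle, scale lengths by $\varepsilon_j$, and take the product with $T^{n-5}$. This gives $A_j$ on $(N,g_{\varepsilon_j})\times T^{n-4}$. Its energy measure tends to $\theta\cH^{n-4}$ on $\{p_+,p_-\}\times T^{n-4}$. The Morrey bound follows from $|F_{A_j}|\le C\varepsilon_j^{-2}$ at scales below $\varepsilon_j$, and from periodicity at larger scales.

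Consider a blow-up at scales $\lambda_j$. If $\lambda_j/\varepsilon_j\to0$, the limit is flat by the curvature bound. Otherwise, recall that before scaling the energy per period outside the two regions $\{\varrho\le R'\}$ is $O(R'^{-2})+o(1)$. So the limit is flat unless $\lambda_j\sim\varepsilon_j$ and the centres stay within $O(\varepsilon_j)$ of $C_{p_\pm}\times T^{n-4}$. In that case it is a dilate of $\cA$ on $Y\times\R^{n-4}$. Since $Y$ is irreducible and $F_\cA(\cdot,\partial_t)=v\eta\neq0$, this connection is not pulled back from a four-dimensional factor. \qed

\subsection{Proof of Theorem \ref{failure}.II}
We make connections bubble along many copies of a shrinking curve by approaching a wall of stability. Limits at walls are studied in general in \cite{CT,Kl}, and harmonic forms on Kummer surfaces in \cite{Ha}. We prove the cases we need directly.

Let $\nu$ be carried by $\{p\}\times T^2$. Split $P$ into the two cosets $P_+\ni p$ and $P_-$ of a subgroup of index two. The divisor $\sum_PC_q$ is the branch locus of a double cover, so there is a line bundle $L_0$ on $N$ with
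\[
L_0^2=\mathcal O\Big(\sum_{P_+}C_q-\sum_{P_-}C_q\Big).
\]
It satisfies $c_1(L_0)^2=-8$ and $L_0\cdot C_p=-1$, and it has degree zero for $g_\varepsilon$. Its harmonic curvature form $f_\varepsilon$ is therefore anti-self-dual, and $2\int_N|f_\varepsilon|^2=64\pi^2$.

Away from $P$, a subsequential limit of $f_\varepsilon$ as $\varepsilon\to0$ lifts to a closed and co-closed $L^2$ form on $T\setminus P$. Such a form extends across $P$ and is constant. Its periods vanish, since $L_0^2$ is trivial off the exceptional curves, so it is zero. The translations by $P$ act transitively on $P$ and preserve $f_\varepsilon$ up to sign. Hence
\begin{equation}\label{abelian}
2|f_\varepsilon|^2dV\rightharpoonup4\pi^2\sum_{q\in P}\delta_q .
\end{equation}

\emph{Step 1: a stable bundle.} Fix $\varepsilon$ and distinct points $t_1,\dots,t_m\in T^2$, with $m\ge1$. Put $M=N\times T^2$ and $Z=C_p\times\{t_1,\dots,t_m\}$. Let $\cL$ be the exterior product of $L_0$ with a flat line bundle on $T^2$ whose square is non-trivial. Then $\det N_Z\cong\cL^2|_Z$, and $H^2(M,\cL^{-2})=0$ by the K\"unneth formula. Under these two conditions Serre's construction \cite[I.5]{OSS} gives a locally free extension
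\[
0\to\cL^{-1}\to\cE\to\cL\otimes\mathcal I_Z\to0 .
\]
The corresponding section $\psi$ of $\cE\otimes\cL$ vanishes transversally, exactly on $Z$.

Subtract $s\,c_1(L_0)$ from the K\"ahler class of $N$. The resulting Ricci-flat product metrics on $M$ converge smoothly to the original one as $s\to0$, and $\deg_s\cL$ is a positive multiple of $s$. Let $s>0$. A line bundle with a non-zero map to $\cE$ either maps into $\cL^{-1}$, and then has negative degree, or is $\cL(-D')$ for a non-zero effective divisor $D'$. The volume of $D'$ is bounded below independently of $D'$ and of small $s$, by Lelong's inequality. So $\cE$ is stable for small $s>0$. By \cite{UY} it carries an $SU(2)$ Hermitian--Yang--Mills connection $A_s$. Since $c_2(\cE)=[Z]-c_1(\cL)^2$,
\begin{equation}\label{mass}
\lim_{s\to0}\int_M|F_{A_s}|^2=64\pi^2+8\pi^2\operatorname{area}Z .
\end{equation}

\emph{Step 2: the limit at the wall.} We claim that
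\begin{equation}\label{wall}
|F_{A_s}|^2dV\rightharpoonup2|f_\varepsilon|^2dV+8\pi^2\cH^2|_Z\qquad\text{as }s\to0 .
\end{equation}
Let $\mu_0$ be a subsequential limit. By monotonicity and $\epsilon$-regularity \cite{Na,Ti}, we may assume that the curvatures and their derivatives are locally bounded outside a closed set $\Sigma'$ with $\cH^2(\Sigma')<\infty$.

Give $\cL$ its Hermitian--Einstein metric, and normalize $\psi$ so that $|\psi|^2$ has mean $1$. The Bochner formula reads $\nabla^*\nabla\psi=c_s\psi$, with constants $c_s\to0$. Hence $\nabla\psi\to0$ and $|\psi|\to1$ in $L^2$. By elliptic estimates, $|\psi|\to1$, $\nabla\psi\to0$ and $\nabla^2\psi\to0$ locally uniformly off $\Sigma'$. In particular $F_{A_s}\psi+F_\cL\psi\to0$ there. Since $|\xi\psi|^2=\frac12|\xi|^2|\psi|^2$ for $\xi\in\mathfrak{su}(2)$, we get $|F_{A_s}|^2\to2|f_\varepsilon|^2$ off $\Sigma'$. Thus $\mu_0\ge2|f_\varepsilon|^2dV$.

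Next consider the normal $4$-discs to $Z$ of a small radius $\delta$. By Eilenberg's inequality, almost every one meets $\Sigma'$ in a finite set. It therefore contains a concentric disc $\mathbb D$ whose boundary misses $\Sigma'$. By Chern's transgression formula, the integral over $\mathbb D$ of the second Chern form of $\cE\otimes\cL$ equals $1$, the index of $\psi$, plus a boundary term. The boundary integrand is bounded by $C(|\nabla\hat\psi|^3+|F||\nabla\hat\psi|)$, where $\hat\psi=\psi/|\psi|$, so it tends to zero. This Chern form equals $\frac1{8\pi^2}\operatorname{tr}(F_{A_s}\wedge F_{A_s})$ plus the bounded form $c_1(\cL)^2$. Therefore
\[
\liminf_{s\to0}\int_{\mathbb D}|F_{A_s}|^2\ge8\pi^2-C\delta^4 .
\]
Integrating along $Z$ by Fatou's lemma and letting $\delta\to0$ gives $\mu_0\ge8\pi^2\cH^2|_Z$. The two lower bounds are mutually singular, and by \eqref{mass} they exhaust the mass. This proves \eqref{wall}.

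\emph{Step 3: the diagonal sequence.} Let $\varepsilon_j\to0$. Since $C_p$ has area $\pi\varepsilon_j^2\to0$, we can choose distinct points $t_{j,i}$ with
\[
8\pi^2\cdot\pi\varepsilon_j^2\sum_i\delta_{t_{j,i}}\rightharpoonup\nu .
\]
Then choose $s_j>0$ small enough. The theorem follows from \eqref{wall} and \eqref{abelian}. \qed

\section{Some preliminaries on Einstein manifolds and Yang--Mills fields}\label{sec:pre}

Let $(M,g,A)$ be as in Theorem \ref{estimate}. From now on constants depend only on the quantities listed there, unless we indicate otherwise.

The Levi-Civita connection of an Einstein metric is Yang--Mills. So $\bF=(F_A,Rm)$ is the curvature of a Yang--Mills connection with group $G\times O(n)$. Put
\[
\mu=|\bF|^2dV,\qquad u=|\bF|^{1/2}.
\]
We use Bishop--Gromov volume comparison freely, together with the following known facts.

\begin{itemize}
\item[(F1)] The Bochner formula \cite{BL} reads $\nabla^*\nabla\bF=\bF*\bF$. Elliptic estimates on the pull-back by $\exp_x$ give $|\nabla^k\bF|(x)\le C_kr(x)^{-k}\sup_{B(x,r(x)/4)}|\bF|$. The same interior estimates give the compactness of $\cK$.

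\item[(F2)] The refined Kato inequality \cite[Theorem 5]{SU} gives $|\nabla\bF|^2\ge\frac n{n-1}\big|\nabla|\bF|\big|^2$.

\item[(F3)] Suppose that $B(x,\rho)$ has curvature at most $c\rho^{-2}$ and injectivity radius at least $\rho$. Then $e^{Cs^2/\rho^2}s^{4-n}\mu(B(x,s))$ is non-decreasing for $s\le\rho$. If it is smaller than some $\epsilon_0(n,G)>0$, then $r(x)\ge s/4$ \cite{Pr,Na,Ti}.

\item[(F4)] Let $r_g$ be the regularity scale of the metric alone. If unit balls have volume at least $v_0$, then by Jiang--Naber \cite[Section 1.1]{JN},
\[
\int_{B(x,1)}|Rm|^2\le C,\qquad\vol\big(B(x,1)\cap\{r_g<t\}\big)\le Ct^4 .
\]
The second bound is given there for the injectivity and harmonic radii. For an Einstein metric the harmonic radius controls $r_g$ from below.

\item[(F5)] The lower Ricci bound gives the following on balls of radius at most $1$, with no lower volume bound \cite{HK,SC}: the $L^1$ mean value inequality for subsolutions, the maximal function theorem, and the $(2,q)$ Sobolev--Poincar\'e inequality for averages, with $q=\frac{2n}{n+2}<2$.
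\end{itemize}

\begin{lem}\label{kato}
We have $u\in W^{1,2}(M)$ and $\int_M|\nabla u|^2\le C\mu(M)$.
\end{lem}

\begin{proof}
Let $w=(|\bF|^2+\delta)^{1/2}$. By (F1) and (F2),
\[
\Delta w\ge\frac{|\nabla\bF|^2-|\nabla w|^2}w-C|\bF|^2\ge\frac{|\nabla w|^2}{(n-1)w}-C|\bF|^2 .
\]
Integrate over $M$ and let $\delta\to0$.
\end{proof}

The next lemma puts the two cases of Theorem \ref{estimate} on the same footing.

\begin{lem}\label{density}
There are a $1$-Lipschitz function $\rho:M\to(0,1]$ and a continuous function $\Theta(x,s)$ on $M\times(0,1]$, non-decreasing in $s$ and constant for $s\ge\rho(x)$, such that:
\begin{itemize}
\item[(a)] $c\,\Theta(x,s)\le s^4\mu(B(x,s))/V(x,s)\le C\,\Theta(x,s)$ for $s\le\rho(x)$;
\item[(b)] $\Theta(x,s)\ge c$ if $5r(x)\le s\le\rho(x)$;
\item[(c)] $\vol\big(B(x,2s)\cap\{\rho<ts\}\big)\le Ct^4V(x,s)$ for $0<s,t\le1$.
\end{itemize}
\end{lem}

\begin{proof}
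For $n>4$ take $\rho=c\,r_g$. By \cite{CGT}, (F3) applies if $c$ is small. Let $\Theta$ be the monotone quantity in (F3), extended as a constant for $s\ge\rho(x)$. Then (a) and (b) hold, and (c) follows from (F4) by scaling.

For $n=4$ take $\rho=1$ and
\[
\Theta(x,s)=V_{-1}(s)\,\mu(B(x,s))/V(x,s),
\]
where $V_{-1}(s)$ is the volume of a hyperbolic ball of radius $s$. This is monotone by Bishop--Gromov, and only (b) needs proof.

Since $r(x)<1$, we have $u\ge1/r(x)$ at some point of $\overline B(x,r(x))$. So the maximum of $(s-d(x,\cdot))u$ on $B(x,s)$ is at least $4$. Let it be attained at $y$, and put $\lambda=1/u(y)$. Then $B(y,2\lambda)\subset B(x,s)$, and $u\le2/\lambda$ on this ball. Thus $r(y)\ge\lambda/2$. By (F1), $|\bF|\ge\frac12\lambda^{-2}$ on $B(y,c\lambda)$. Hence
\[
\mu(B(x,s))\ge c\lambda^{-4}V(y,\lambda)\ge cs^{-4}V(x,s).\qedhere
\]
\end{proof}

\section{Yang--Mills energy identity over degenerating Einstein manifolds}\label{sec:main}

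\subsection{The sublevel sets of the regularity scale}
The following decomposition replaces the missing upper bound on $\Theta$.

\begin{prop}\label{decomp}
Let $K\ge128$ be dyadic. For every dyadic $s\le1$ there is a decomposition $\{r\le s/(5K)\}=T_s\cup Z_s$ such that
\begin{gather}
\vol(T_s\cap B(x,s))\le CK^{-4}\log K\;V(x,s)\quad\text{for all }x,\label{thin}\\
\sum_s(s/K)^{-4}\vol Z_s\le C(\log K)^3\mu(M).\label{pack}
\end{gather}
The constants do not depend on $K$.
\end{prop}

\begin{proof}
The dyadic scales fall into $\log_2K$ progressions $s_k=s_0K^{-k}$, $k\ge0$. We treat one progression and prove \eqref{pack} for it with $(\log K)^2$. Write $s=s_k$ and $\tau=s_{k+1}$.

Suppose $r(z)\le\tau/5$ and $\rho(z)\ge100\tau$. By Lemma \ref{density},
\begin{equation}\label{lower}
\mu(B(z,\tau))\ge c\,\tau^{-4}V(z,\tau).
\end{equation}
Hence there is $\epsilon_1>0$, independent of $K$, such that $\Theta(y,s)\ge\Theta(y,3\tau)\ge\epsilon_1$ for all $y\in B(z,2\tau)$.

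Say that a point $y\in M$ \emph{jumps at $k$} if
\[
\Theta(y,s_k)\ge\max\{2\Theta(y,s_{k+1}),\epsilon_1\}.
\]
Let $Z_s$ be the set of $z$ such that $r(z)\le\tau/5$, $\rho(z)\ge100\tau$, and every point of $B(z,2\tau)$ jumps at $k$. Let $T_s$ be the rest of $\{r\le\tau/5\}$.

\emph{Step 1: proof of \eqref{thin}.} By Lemma \ref{density}(c) it suffices to treat $T'=T_s\cap\{\rho\ge100\tau\}$. Each $z\in T'$ lies within $2\tau$ of a point $y$ with $\Theta(y,s)<2\Theta(y,\tau)$.

Put $\sigma=\min(s,\rho)$. Fix $z_0\in T'$ and let $\sigma_0=\sigma(z_0)\ge100\tau$. Take a maximal $6\tau$-separated set $\{z_i\}$ in $T'\cap B(z_0,\sigma_0/10)$, and let $y_i$ be the associated points. The balls $B(y_i,\tau)$ are disjoint and lie in $B'=B(z_0,\sigma_0/5)$. Also $\frac45\sigma_0\le\sigma(y_i)\le\frac65\sigma_0$, so $B'\subset B(y_i,\sigma(y_i))$. Since $\Theta(y_i,s)=\Theta(y_i,\sigma(y_i))$, Lemma \ref{density}(a) gives
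\[
\frac{\tau^4\mu(B(y_i,\tau))}{V(y_i,\tau)}\ge c\,\frac{\sigma_0^4\,\mu(B')}{V(z_0,\sigma_0)}>0 .
\]
Multiplying by $V(y_i,\tau)$ and summing, we find $\sum_iV(y_i,\tau)\le C(\tau/\sigma_0)^4V(z_0,\sigma_0)$. Therefore
\[
\vol\big(T'\cap B(z_0,\sigma_0/10)\big)\le C\tau^4\int_{B(z_0,\sigma_0/50)}\sigma^{-4}dV .
\]
Vitali's covering lemma now gives
\[
\vol(T'\cap B(x,s))\le C\tau^4\int_{B(x,2s)\cap\{\sigma\ge\tau\}}\sigma^{-4}dV .
\]
By Lemma \ref{density}(c), each of the $O(\log K)$ dyadic ranges of $\sigma$ contributes at most $Cs^{-4}V(x,s)$ to the integral. This proves \eqref{thin}.

\emph{Step 2: a weighted lower bound on the energy.} Let $N_k(y)$ be the number of indices $l\ge k$ at which $y$ jumps. It is a bounded function on $M$, because $\Theta(\cdot,t)\to0$ uniformly as $t\to0$. Each jump at least doubles $\Theta$, so
\begin{equation}\label{growth}
\Theta(y,s_{k+i})\ge2^{N_k(y)-i-1}\epsilon_1\qquad\text{for }0\le i<N_k(y).
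\end{equation}
We claim that for every $z\in Z_s$,
\begin{equation}\label{claim}
\int_{B(z,2\tau)}N_k^{-2}\,d\mu\ge c(\log K)^{-2}\tau^{-4}V(z,\tau).
\end{equation}

Put $h=2-d(z,\cdot)/\tau$ and $H=\sup_{B(z,2\tau)}hN_k$. Let $C_1=C_1(n)$ be large. If $H\le C_1\log K$, then $N_k\le C_1\log K$ on $B(z,\tau)$, and \eqref{claim} follows from \eqref{lower}.

Otherwise choose $y\in B(z,2\tau)$ with $h(y)N_k(y)\ge H/2$, and write $m=N_k(y)$. Then $m\ge H/4$ and $h(y)\ge2/m$. On $B(y,\tau/m)$ we have $h\ge h(y)/2$. So this ball lies in $B(z,2\tau)$, and $N_k\le4m$ on it.

Let $i$ be the least integer with $K^{i-1}\ge m$, and put $t=s_{k+i}$. Then $\tau/(Km)<t\le\tau/m$, and $i+1\le m/2$ if $C_1$ is large. By \eqref{growth} and Lemma \ref{density}(a),
\[
\int_{B(y,t)}N_k^{-2}d\mu\ge c\,m^{-2}2^{m/2}t^{-4}V(y,t)\ge c\,2^{m/2}m^{-n-2}K^{-n}\,\tau^{-4}V(z,\tau).
\]
Since $m\ge\frac14C_1\log K$, we have $2^{m/2}m^{-n-2}K^{-n}\ge1$ for large $C_1$. This proves \eqref{claim}.

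\emph{Step 3: proof of \eqref{pack}.} Divide \eqref{claim} by $V(z,\tau)$ and integrate over $z\in Z_s$. By Fubini's theorem,
\[
s_{k+1}^{-4}\vol Z_{s_k}\le C(\log K)^2\int_{\{y\text{ jumps at }k\}}N_k^{-2}\,d\mu .
\]
As $k$ runs over the jumps of a fixed point $y$, the numbers $N_k(y)$ are distinct positive integers. So the integrals on the right sum to at most $2\mu(M)$.
\end{proof}

\subsection{Proof of Theorem \ref{estimate}}
Let $K$ be a large dyadic number, to be fixed below. For $k\ge0$ put
\[
s_k=K^{-k},\qquad U_k=\{r\le s_k/5\},\qquad I_k=s_k^{-2}\int_{U_k}u^2 .
\]
Only finitely many $I_k$ are non-zero. With $q$ as in (F5), let
\[
\mathcal M(x)=\sup_{s\le1}\Big(\frac1{V(x,s)}\int_{B(x,s)}|\nabla u|^q\Big)^{1/q}.
\]
By the maximal function theorem and Lemma \ref{kato}, $\int\mathcal M^2\le C\mu(M)$.

Cover $U_{k+1}$ by balls $B$ of radius $s_k/20$ which are centred on $U_{k+1}$ and have bounded overlap. They lie in $U_k$. Call $B$ \emph{thin} if $\vol(B\cap U_{k+1})\le K^{-3}\vol B$, and \emph{thick} otherwise.

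Let $B$ be thin, and let $u_B$ be the mean of $u$ on $B$. The Sobolev--Poincar\'e inequality gives $\int_B|u-u_B|^2\le Cs_k^2\vol B\,\inf_B\mathcal M^2$. At least half of $B$ lies outside $U_{k+1}$. Hence
\[
\int_{B\cap U_{k+1}}u^2\le2\int_B|u-u_B|^2+2K^{-3}\int_Bu^2\le Cs_k^2\int_{B\setminus U_{k+1}}\mathcal M^2+2K^{-3}\int_Bu^2 .
\]

Let $B$ be thick. We have $U_{k+1}=T_{s_k}\cup Z_{s_k}$, so for large $K$ the estimate \eqref{thin} gives
\[
\vol B\le2K^3\vol(B\cap Z_{s_k}).
\]
On the union of the thick balls we treat separately the sets $\{u\le1/s_{k+1}\}$ and $\{u>1/s_{k+1}\}$. Summing over all balls, we obtain
\[
I_{k+1}\le\frac CKI_k+CK^2\int_{U_k\setminus U_{k+1}}\mathcal M^2+CK^3s_{k+1}^{-4}\vol Z_{s_k}+s_{k+1}^{-2}\int_{\{u>1/s_{k+1}\}}u^2,
\]
with $C$ independent of $K$.

Fix $K\ge2C$ and sum over $k$. The sets $U_k\setminus U_{k+1}$ are disjoint. The third terms are summed by \eqref{pack}. The last terms sum to at most $2\int u^4=2\mu(M)$. Thus $\sum_kI_k\le C(I_0+\mu(M))$, and
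\[
\int_M\frac{|\bF|}{r^2}\le25\int_Mu^2+C\sum_kI_k\le C\int_M(1+|\bF|^2).
\]

It remains to bound the Hessian. On $B(x,r(x))$ we have $\Delta|\bF|\ge-Cr(x)^{-2}|\bF|$. By (F1) and the mean value inequality,
\[
|\nabla^2\bF|(x)\le\frac C{r(x)^2V(x,r(x))}\int_{B(x,r(x)/2)}|\bF| .
\]
The function $r$ is comparable to $r(x)$ on this ball. Integrating in $x$ therefore gives $\int|\nabla^2\bF|\le C\int r^{-2}|\bF|$. \qed

\subsection{Proof of Theorem \ref{main}}
The integrals $\int|Rm(g_j)|^2$ are bounded. This follows from (F4) under (H1), and from the Gauss--Bonnet formula for Einstein $4$-manifolds under (H2). Hence $\mu_j(M_j)$ is bounded. Pass to a subsequence along which the volumes converge and the $1$-Lipschitz functions $r_j$ converge uniformly. Below, constants may also depend on the bounds in the hypotheses.

\emph{Proof of {\rm(1)}.} On compact subsets of $X\setminus\Sigma$, (F1) bounds all derivatives of both curvatures. The injectivity radius is bounded below there by \cite{CGT}. This gives smooth subconvergence.

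Divide \eqref{lower} by $V(z,\tau)$, integrate in $z$, and use Lemma \ref{density}(c). This gives $\vol\{r_j\le t\}\le Ct^4$. Consequently there are at most $Ct^{4-n}$ disjoint balls of radius $t$ centred on $\Sigma$, and $\cH^{n-4}(\Sigma)<\infty$.

\emph{Proof of {\rm(2)}.} Let $\fe_j$ be the image of $|F_{A_j}|^2dV$ under $x\mapsto(x,b_j(x))$. Along a subsequence, $\fe_j\rightharpoonup\fe$ on the compact space $W\times\cK$.

The function $e(h,B)=|F_B|^2(0)$ is continuous on $\cK$, and $e(b_j(x))=r_j(x)^4|F_{A_j}|^2(x)$. So $\fe_j=e\,\fm_j$, and $\fm_j$ converges vaguely to $e^{-1}\fe$ on $W\times\fB$. By Theorem \ref{estimate},
\[
\fe_j\{e<\delta^2\}=\int_{\{r_j^2|F_{A_j}|<\delta\}}|F_{A_j}|^2\le\delta\int_{M_j}\frac{|F_{A_j}|}{r_j^2}\le C\delta .
\]
The set $\{e<\delta^2\}$ is open, so $\fe\{e=0\}=0$. Therefore $\fe=e\,\fm$ over $\Sigma$.

The projection of $\fe$ to $W$ is the limit of the energy measures. If the volumes stay bounded below, it equals $|F_{A_\infty}|^2dV$ on $X\setminus\Sigma$, by (1). If they tend to zero, it vanishes on $X\setminus\Sigma$, because $|F_{A_j}|\le r_j^{-2}$. This proves \eqref{identity}.

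\emph{Proof of {\rm(3)}.} Work on $M_j$, and let $R\ge1$ and $K\ge128$ be dyadic. If $Rr(x)\le1$, let $s(x)$ be the least dyadic number which is at least $Rr(x)$, and put
\[
f_{R,K}(x)=\frac{\vol\big(B(x,s(x))\cap\{r\le s(x)/(5K)\}\big)}{V(x,s(x))}.
\]
Otherwise put $f_{R,K}(x)=0$. Where $s(x)=s$ we have $|\bF|^2\le16R^4s^{-4}$. Proposition \ref{decomp} and Fubini's theorem give
\[
\int f_{R,K}\,d\mu_j\le CK^{-4}\log K+CR^4\sum_ss^{-4}\vol Z_s\le CR^4K^{-4}(\log K)^3 .
\]
Hence the function
\[
w_j=\sum_{R,K}R^{-5}K^4(\log K)^{-5}f_{R,K}
\]
satisfies $\int w_j\,d\mu_j\le C$.

For $a>0$, let $\mathcal G_a\subset W\times\cK$ be the closed set of subsequential limits of $(x_j,b_j(x_j))$ with $w_j(x_j)\le a$. By Chebyshev's inequality, its complement has $\fe$-measure at most $C/a$. So $\fm$-almost every $(x,b)$ lies in some $\mathcal G_a$.

Take such a point and a corresponding sequence $x_j$. Then $\lambda_j=r_j(x_j)\to0$, because $x\in\Sigma$. Along a subsequence, $(M_j,\lambda_j^{-2}g_j,x_j)$ converges to a complete non-collapsed limit space, and $r_j/\lambda_j$ converges to a $1$-Lipschitz function $\hat r$ on it. On $\{\hat r>0\}$ the metrics and connections converge smoothly, as in (1). The limit metric is Ricci-flat, and the germ at the base point is $b$.

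In the rescaled metric, the bound $w_j(x_j)\le a$ gives
\[
\vol\big(B(x_j,R)\cap\{r_j/\lambda_j\le t\}\big)\le C(R,a)\,t^4|\log t|^5
\]
for each $R$, all small $t$ and all large $j$. By the packing argument in (1), the set $\{\hat r=0\}$ has Hausdorff dimension at most $n-4$. \qed

\end{document}
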